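\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\lct}{lct}

\begin{document}

\title[Subadjunction]{Subadjunction of virtual canonical divisors for a subscheme with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
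\keywords{adjunction, local complete intersection, obstruction sheaf, effective freeness, Fourier transform}

\begin{abstract}
We prove a subadjunction formula for projective local complete intersections, and more generally for quasi-smooth derived schemes, with no assumption on the singularities. It comes with a vanishing theorem and gives effective freeness and base point free theorems. The proof uses the Fourier transform of Hodge modules on the normal bundle.
\end{abstract}

\maketitle

\section*{Introduction}

We work over $\mathbb C$. A local complete intersection $Y$ in a smooth projective variety $X$ has the canonical divisor $K_Y=K_X|_Y+\det N$, where $N$ is the normal bundle. If $Y$ is semi-log canonical, then the vanishing and base point free theorems hold for $K_Y$ ([F]). For worse singularities even the Kodaira vanishing fails ([AJ]). The simplest example is a multiple divisor $Y=kS$ with $S$ smooth. Here $K_Y|_S=K_S+(k-1)S|_S$, and the last term can be negative.

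This term does not depend on $X$. It is the product of the number $1-\frac1k$, which measures the distance of $Y$ from being log canonical, and the class of $T^1_Y|_S=\cO_S(kS)$. We shall show that these two invariants account for the whole failure, in any codimension and for any singularities.

It is natural, and necessary for the proof of part (4) below, to allow more equations than the codimension. So let $Y$ be a \emph{projective quasi-smooth derived scheme}. This is a closed derived subscheme of a projective space $X$ which is locally given by the Koszul complex of $r$ functions. Local complete intersections are the case of regular sequences. Let $I\subset\cO_X$ be the ideal generated by the equations; we may assume that $I\ne0$. Let $Z$ be its reduced zero set and $n=\dim Z$. The normal bundle $N$ has rank $r$, and $K_Y=K_X|_Y+\det N$ is the \emph{virtual canonical divisor}. We put
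\[
\Ob=\operatorname{Coker}(T_X|_Z\to N|_Z),\qquad
\tau=r-\min_{y\in Z}\lct_y(X,I).
\]
The \emph{obstruction sheaf} $\Ob$ is $T^1_Y|_Z$ for a local complete intersection. We have $0\le\tau\le\max_y\dim\Ob\otimes\,\mathbb C(y)$. Let $\xi$ denote the tautological class on $\PP(\Ob)=\operatorname{Proj}\Sym\Ob$. Cohomology groups on $Y$ are taken with respect to the derived structure sheaf.

\begin{theorem}
Let $Y$ be a projective quasi-smooth derived scheme, and $\Theta$ a nef $\Q$-line bundle on $Z$ such that $\tau\xi+\Theta$ is nef on $\PP(\Ob)$. Let $D$ be a line bundle on $Y$ such that $A=D-K_Y-\Theta$ is ample.

\textup{(1)} $H^i(Y,D)=0$ for all $i>0$.

\textup{(2)} For every closed point $y$ there exist a subvariety $W\subset Z$ through $y$ and an ideal $\cI\subset\cO_W$ with $\cI_y=\cO_{W,y}$, independent of $D$, which have the following properties.
\begin{itemize}
\item[(a)] Every element of $H^0(W,\cI\otimes D)$ is the restriction of an element of $H^0(Y,D)$.
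\item[(b)] For every ample $\Q$-line bundle $H$ on $Z$, there is an effective $\Q$-divisor $D_W$ on the normalization $\widetilde W$ such that
\[
(K_Y+\Theta+H)|_{\widetilde W}\sim_\Q K_{\widetilde W}+D_W
\]
and the multiplier ideal $\cJ(\widetilde W,D_W)$ equals $\cI$. In particular, $W$ is normal and the pair is KLT near $y$.
\end{itemize}

\textup{(3)} If $A^{\dim V}\cdot V>\binom{n+1}{2}^{\dim V}$ for all positive dimensional subvarieties $V\subset Z$ through $y$, then $D$ has a section which does not vanish at $y$.

\textup{(4)} Assume that $\Ob$ is nef. If $B$ is a nef line bundle on $Y$ and $aB-K_Y$ is ample for some $a>0$, then $|mB|$ is free for all $m\gg0$.
\end{theorem}

A suitable $\Theta$ always exists. Let $L$ be an ample line bundle, and $a\ge0$ a rational number such that $\xi+aL$ is nef. Then
\[
|K_Y+mL|\ \text{ is free for }\ m>a\tau+\tfrac12n(n+1).
\]
If $\Ob$ is nef, then we can take $\Theta=0$. Thus a projective local complete intersection with nef $T^1$, or with nef normal bundle in some smooth variety, satisfies the Kodaira vanishing, the base point free theorem and the theorem of Angehrn and Siu [AS] in their usual form. It may be reducible, non-reduced and far from log canonical. The coefficient $\tau$ cannot be lowered (Example 6).

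Subadjunction for a minimal center of a log canonical pair was obtained by Kawamata, in codimension 2 from the moduli of pointed rational curves [K1], and in general from Hodge theory [K2]. For smooth varieties, the quadratic bound of [AS] has recently been improved to a linear one [H] and to Fujita's bound [O]. For arbitrary local complete intersections, it was known that $H^i(Y,-L)=0$ for $i$ smaller than the codimension of the singular locus ([AJ], [BBLSZ]). Some other cases of Theorem 1 follow from standard results, by using a global equation of $Y$. For a hypersurface in a smooth variety one can use quasi-log structures [A], and for a fiber of a morphism between smooth varieties the relative theorems of [KMM]. For the zero scheme of a section of a nef vector bundle, (1) follows from Le Potier's theorem ([L, 7.3]). In general $N$ does not extend to a neighborhood of $Y$, and there is no such equation.

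We first filter $\cO_Y$ by the complexes of Skoda type of Ein and Lazarsfeld ([L, 9.6]), in the range where they are not exact. The graded pieces are Koszul complexes of a Hodge module on $N$. Hodge theory on $N$ would require positivity of $N^*$, which is the wrong sign. After the Fourier transform, the same complexes become parts of a graded de Rham complex on $N^*$, and the required positivity is that of $N$. The Hodge theory of this transform is due to Chen and Dirks [CD] and T.~Saito [Sa]. It was applied to local invariants of complete intersections in [D].

\section{Proof of the main theorem}

For $\chi>0$ let $V^\chi=\cJ(X,I^{\chi-\epsilon})$, where $0<\epsilon\ll1$, and let $V^\chi=\cO_X$ for $\chi\le0$. We set
\[
G=\bigoplus_{\chi\in\Q}G^\chi,\qquad G^\chi=\omega_X\otimes V^\chi/V^{\chi+\epsilon}.
\]
This is a graded $\Sym N^*$-module through the surjection $N^*\to I/I^2$. Near a point $y$ we have $G^\chi=0$ for $\chi<\lct_y(X,I)$. For any graded $\Sym N^*$-module $G'$, we denote by $K^c(G')$ the Koszul complex
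\[
\bigl[\wedge^rN^*\otimes G'^{\,c-r}\to\cdots\to N^*\otimes G'^{\,c-1}\to G'^{\,c}\bigr]\otimes\det N,
\]
placed in degrees $-r,\dots,0$.

\begin{lemma}
There exist $\cO_Y$-modules $\Phi^c$ for real $c\ge0$, with compatible morphisms $\Phi^{c'}\to\Phi^c$ for $c'\ge c$, which satisfy the following conditions.

\textup{(1)} $\Phi^0\simeq\cO_Y$, $\Phi^c\simeq0$ for $c>r$, and there are only finitely many jumps.

\textup{(2)} The cone of $\omega_Y\otimes\Phi^{c+\epsilon}\to\omega_Y\otimes\Phi^c$ is $K^c(G)$.

\textup{(3)} If $c=\lct_y(X,I)$, then near $y$ the morphism $\Phi^c\to\cO_Y$ is an equivalence, and $\omega_Y\otimes\Phi^c\to K^c(G)$ is the restriction to the subscheme defined by $V^{c+\epsilon}$.
\end{lemma}

\begin{proof}
Let $\cR$ be the extended Rees algebra of $Y$ in $X$, which defines the deformation to the normal bundle ([KR], [He]). It is a graded derived $\cO_X[t]$-algebra. If $f_1,\dots,f_r$ are local equations of $Y$, then $\cR$ is the derived quotient of $\cO_X[t,u_1,\dots,u_r]$ by the $tu_i-f_i$, where $\deg t=-1$ and $\deg u_i=1$. We have $\cR[t^{-1}]=\cO_X[t^{\pm1}]$, and the derived quotient by $t$ is $\Sym_{\cO_Y}N^*$. There is a homomorphism $\cR\to\cO_Y[t]$, which is locally the derived quotient by the $u_i$. For a local complete intersection, $\cR$ is simply $\bigoplus_{k\in\mathbb Z}I^kt^{-k}$.

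Since $IV^\chi\subset V^{\chi+1}$, the sheaf $\mathcal V_c=\bigoplus_kV^{c+k}t^{-k}$ is a graded $\cR$-submodule of $\cO_X[t^{\pm1}]$. We define $\Phi^c$ to be the part of degree $0$ of $\mathcal V_c\otimes^L_{\cR}\cO_Y[t]$. Locally it is the subcomplex
\[
\wedge^r\cO_X^r\otimes V^{c-r}\to\cdots\to\cO_X^r\otimes V^{c-1}\to V^c
\]
of the Koszul complex of the $f_i$. Hence the homomorphism $\cR\to\mathcal V_0$ induces an equivalence $\cO_Y\simeq\Phi^0$. For $c>r$ this is the Skoda complex, which is exact ([L, 9.6.C]). The jumping numbers of $I$ are rational and discrete, so we obtain (1).

The sheaf $\mathcal V_c/\mathcal V_{c+\epsilon}$ is annihilated by $t$. Therefore its derived tensor product with $\cO_Y[t]$ over $\cR$ equals that with $\cO_Y$ over $\Sym N^*$. The Koszul resolution of the zero section gives (2). Part (3) follows from the local description, since $V^\chi=\cO_X$ near $y$ for $\chi\le c$.
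\end{proof}

From now on $N$ denotes the restriction of the normal bundle to $Z$, or its total space. It extends to a vector bundle on a smooth variety containing $Z$, for example on the product of $X$ and a Grassmannian. We use such an extension in order to speak of $\mathcal D$-modules on $N$ and $N^*$. All $\mathcal D$-modules are right modules. We recall five known results.

\smallskip
(H1) ([S1], [S2], [De], [SY].) Let $\mathbb V$ be a polarized complex variation of Hodge structure with quasi-unipotent local monodromy on a smooth dense open subset of a variety $T$. We denote by $\cS(\cM)$ the first non-zero term of the Hodge filtration of the intermediate extension $\cM=\IC(\mathbb V)$. It is a torsion free $\cO_T$-module. It consists of the forms of top degree, with values in the smallest non-zero Hodge bundle of $\mathbb V$, which are locally $L^2$ on $T$. We call $\cM$ a \emph{simple Hodge module} if $\mathbb V$ is irreducible. The filtered $\mathcal D$-module of a polarizable pure Hodge module is a direct sum of simple Hodge modules. Only such direct summands will occur below.

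\smallskip
(H2) ([S1], [S2], [SY].) If $T$ is projective and $L$ is ample, then $H^i(T,\gr^F_p\DR(\cM)\otimes L)=0$ for $i>0$. Let $g:T\to T'$ be a projective morphism. The filtered direct image of $\cM$ is strict, and $\gr^F\DR$ commutes with it. We have $R^bg_*(\cS(\cM)\otimes L)=0$ for $b>0$ if $L$ is $g$-ample. If $T'$ is projective and $L'$ is ample on it, then $H^i(T',R^bg_*\cS(\cM)\otimes L')=0$ for $i>0$ and all $b$. If $g$ is surjective and $g_*\cS(\cM)\ne0$, then $g_*\cS(\cM)=\cS(\IC(\mathbb W))$ for a variation $\mathbb W$ as in (H1) on an open subset of $T'$. The Hodge metric on this sheaf is given by integration along the fibers.

\smallskip
(H3) ([K2], [FF].) Let $\mathbb W$ be a variation as in (H1) on the complement of a simple normal crossing divisor in a smooth variety, and assume that its smallest non-zero Hodge bundle has rank one. Then this bundle extends to a $\Q$-line bundle whose local generators have Hodge norm bounded from below and of at most logarithmic growth. The curvature current is semipositive with zero Lelong numbers. On a projective variety, a $\Q$-line bundle with such a metric is nef.

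\smallskip
(H4) ([BMS], [CD].) Take the nearby cycles of the constant Hodge module on $X\times\Gm$ in the ordinary deformation to the normal cone of $I$. We obtain a mixed Hodge module $\cM$ on $N$, supported on the normal cone. It is \emph{monodromic}: $\cM=\bigoplus_\chi\cM^\chi$, where the Lie derivative along the Euler vector field has the generalized eigenvalue $\chi$ on $\cM^\chi$. We call $\chi$ the \emph{degree}. The Hodge filtration respects the grading, and we index it to begin with $F_0$.

Locally, let $B_f$ be the direct image of $\omega_X$ under the graph embedding of $(f_1,\dots,f_r)$. Then $\cM^\chi$ is represented by $\gr_V^\chi B_f$ with the induced Hodge filtration, and the $V$-filtration induces $\omega_X\otimes V^\chi$ on $F_0B_f=\omega_X$. Thus
\[
F_0\cM=G.
\]
This identification is global, because both sides are the same subquotient of the direct image of $\omega_{X\times\Gm}$. Moreover, $F_kB_f$ is generated from $F_0B_f$ by at most $k$ differentiations, each of which lowers $V$ by at most one. Hence, over a neighborhood of $y$,
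\begin{equation}\label{bound}
F_k\cM^\chi=0\qquad\text{if }\chi+k<\lct_y(X,I).\tag{$*$}
\end{equation}

\smallskip
(H5) ([CD], [Sa].) The Fourier transform of a monodromic $\mathcal D$-module $\cM'$ on $N$ is the module $\widehat{\cM'}=\cM'\otimes\det N$ on $N^*$. The actions of the linear functions and of the constant vector fields along the fibers are exchanged, up to sign. This is an equivalence of categories. If $\cM'$ underlies a pure Hodge module, then $\widehat{\cM'}$ underlies a direct sum of pure Hodge modules, and up to a shift of the index $p$ its Hodge filtration is
\[
F_p\widehat{\cM'}{}^{\,r-\chi}=F_{p-\lceil\chi\rceil}\cM'^{\,\chi}\otimes\det N.
\]
In particular, the transform of a simple Hodge module is a simple Hodge module.

\smallskip
We refine the weight filtration of $\cM$ to a filtration
\[
0=\cM_0\subset\cM_1\subset\cdots\subset\cM_l=\cM
\]
whose quotients $\cM'_j=\cM_j/\cM_{j-1}$ are simple Hodge modules. We put
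\[
G_j=F_0\cM_j,\qquad G'_j=G_j/G_{j-1}=F_0\cM'_j,\qquad \cN_j=\widehat{\cM'_j}.
\]
The supports of $\cM'_j$ and $\cN_j$ are irreducible cones with the same image $W_j\subset Z$. The sheaf $G'_j$ is either zero or $\cS(\cM'_j)$. So each of its graded pieces is a torsion free $\cO_{W_j}$-module.

We write $\xi$ also for the tautological class on $\PP(N)=\operatorname{Proj}\Sym N$, the space of lines in $N^*$.

\begin{lemma}
If $0<w\le\tau$ and $H$ is an ample $\Q$-line bundle on $Z$, then $w\xi+\Theta+H$ is ample on $\PP(N)$.
\end{lemma}

\begin{proof}
A morphism from a smooth projective curve $C$ to $\PP(N)$ gives an invertible quotient $Q$ of the pull-back of $N$. If the induced homomorphism from $T_X$ to $Q$ is not zero, then $\deg Q\ge0$, because $X$ is a projective space. Otherwise $C$ maps to $\PP(\Ob)$. In both cases $(\tau\xi+\Theta)\cdot C\ge0$. As $\Theta$ is nef, $w\xi+\Theta$ is nef. It is also ample over $Z$, so $w\xi+\Theta+kH$ is ample for $k\gg0$. Our class is a convex combination of these two.
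\end{proof}

\begin{theorem}
Let $L$ be a line bundle on $Z$ such that $L-\Theta$ is ample. Then
\[
H^i(Z,K^c(G'_j)\otimes L)=0
\]
for all $i>0$, all $j$ and all $c\le r$.
\end{theorem}

\begin{proof}
We may assume that the complex is not zero. Then $G^\chi\ne0$ for some $\chi\le c$, so that $w=r-c$ satisfies $0\le w\le\tau$.

Let us begin with the case $w>0$. Let $\pi:N^*\to Z$ be the projection. We claim that
\begin{equation}\label{koszul}
K^c(G'_j)=\bigl(\pi_*\gr^F_{\lceil c\rceil}\DR(\cN_j)\bigr)^w,\tag{$**$}
\end{equation}
where the superscript denotes the part of degree $w$. The term of $\gr^F_p\DR(\cN_j)$ in the position $-k$ is $\gr^F_{p-k}\cN_j\otimes\wedge^kT$, where $T$ is the tangent bundle of the ambient total space. The bundle $T$ is an extension of the tangent bundle $T_0$ of the base, which has degree $0$, by $N^*$, which has degree $-1$. By (H5), for $p=\lceil c\rceil$ the part of degree $w$ of this term is filtered by the sheaves
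\[
\gr^F_{a-k}\cM_j'^{\,c-a}\otimes\det N\otimes\wedge^aN^*\otimes\wedge^{k-a}T_0,\qquad 0\le a\le k.
\]
Only $a=k$ contributes, since $F_{-1}\cM=0$. The vertical vector fields act by multiplication by the linear functions on $N$, up to sign. This proves \eqref{koszul}.

If a Hodge module is supported on the zero section, then its graded de Rham complex is quasi-isomorphic to that of a Hodge module on the base. Hence it is acyclic in all non-zero degrees. So we may assume that the support $C$ of $\cN_j=\IC(\mathbb V)$ is not contained in the zero section. Let $P\subset\PP(N)$ be the projectivization of $C$.

The monodromy of $\mathbb V$ along the $\Gm$-orbits is a scalar of finite order, say $m$. We take a finite surjective morphism $P'\to P$ from a variety on which $\xi\sim mH_0$ for a line bundle $H_0$ ([L, 4.1.10]). Let $q:C'\to P'$ be the total space of $-H_0$. The $m$-th power gives a projective morphism $b:C'\to C$, which is finite over the complement of the zero section. The variation $b^*\mathbb V$ has trivial monodromy along the fibers of $q$, so it is constant on them. Hence $\IC(b^*\mathbb V)=q^*\cN_0[1]$ for a Hodge module $\cN_0$ on $P'$. The module $\cN_j$ is a direct summand of $\mathcal H^0b_*(q^*\cN_0[1])$, and the other cohomology modules of this direct image are supported on the zero section.

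These filtered modules and the morphisms between them are $\Gm$-equivariant, where $\Gm$ acts on $C$ through the $m$-th power. By strictness, the right hand side of \eqref{koszul} is therefore a direct summand of the direct image on $Z$ of the part of degree $mw$ of
\[
q_*\gr^F\DR(q^*\cN_0[1]).
\]
This part is zero unless $mw$ is an integer. In that case we separate the forms which contain the differential of the fiber coordinate from those which do not. We find that it is an extension of two complexes of the form
\[
\gr^F_{p}\DR(\cN_0)\otimes\cO(mwH_0),\qquad \gr^F_{p'}\DR(\cN_0)\otimes\cO(mwH_0)[1].
\]
By Lemma 3, $mwH_0+L$ is ample on $P'$. So the assertion follows from (H2).

It remains to treat the case $c=r$. As $\cM'_j$ is simple, its degrees lie in one class modulo $\mathbb Z$, and so they are integers. Since $G'_j$ is non-zero and has only positive degrees, the support of $\cM'_j$ is not contained in the zero section. Its variation has trivial monodromy along the orbits, so it descends to a subvariety of $\operatorname{Proj}\Sym N^*$. Let $\cS_0$ be the corresponding sheaf of (H1), and $g$ the projection from $\operatorname{Proj}\Sym N^*$ to $Z$. By applying (H1) and (H2) on the blow-up of the zero section, we obtain
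\[
G'_j=\bigoplus_{k\ge1}g_*\cS_0(k),\qquad R^bg_*\cS_0(k)=0\quad(b,k\ge1).
\]
The Koszul complex with the terms $\wedge^aN^*\otimes\cS_0(r-a)$, $0\le a\le r$, is exact. If we remove the term $a=r$ and apply $Rg_*$, then we get
\[
K^r(G'_j)\simeq Rg_*\cS_0[r-1].
\]
The sheaves $R^bg_*\cS_0$ vanish for $b>r-1$, and their tensor products with the ample bundle $L$ have no higher cohomology by (H2).
\end{proof}

The next theorem is the source of the subadjunction formula.

\begin{theorem}
Let $y\in Z$ be a closed point, $c=\lct_y(X,I)$, and $j$ the smallest index such that $(G_j^c)_y=(G^c)_y$. Put $W=W_j$.

\textup{(1)} We have $y\in W$ and $K^c(G'_j)=\cI\otimes\omega_Y$ for an ideal $\cI\subset\cO_W$ which is trivial near $y$. Near $y$, the morphism $K^c(G)=K^c(G_j)\to K^c(G'_j)$ is the restriction to $W$.

\textup{(2)} Let $H$ be an ample $\Q$-line bundle on $Z$. Then there exist a projective resolution $\nu:W'\to W$, a $\Q$-divisor $\Delta$ with simple normal crossing support and a nef $\Q$-divisor $M$ on $W'$ such that
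\[
\nu^*(K_Y+\Theta+H)\sim_\Q K_{W'}+\Delta+M,\qquad \nu_*\cO_{W'}(-\lfloor\Delta\rfloor)=\cI.
\]
\end{theorem}

\begin{proof}
(1) Near $y$ we have $G^c=\omega_X\otimes\cO_X/V^{c+\epsilon}$, and its stalk at $y$ is not zero. So the stalk of $G_j'^{\,c}$ at $y$ is a non-zero cyclic module. Since $G_j'^{\,c}$ is torsion free on $W$, we have $y\in W$, and $G_j'^{\,c}=\omega_X|_W$ near $y$. The torsion free sheaves $G_j'^{\,\chi}$ with $\chi<c$ vanish near $y$, hence everywhere. Thus $K^c(G'_j)$ is the single sheaf $\cE=G_j'^{\,c}\otimes\det N$.

The ideal $V^{c+\epsilon}$ vanishes on $W$, because it does so near $y$. So the restriction gives a homomorphism $G_j^c\to\omega_X|_W$. It agrees near $y$ with the surjection $G_j^c\to G_j'^{\,c}$. Both targets are torsion free on $W$, so the two kernels are equal. This identifies $\cE$ with a subsheaf $\cI\otimes\omega_Y$ of $\omega_Y|_W$.

(2) If $p<\lceil c\rceil$ and $k=p-\lceil\chi\rceil$, then $\chi+k\le p<c$. By \eqref{bound} and (H5), $F_p\cN_j$ vanishes over a neighborhood of $y$. Since $\cN_j$ is simple, $F_p\cN_j=0$ everywhere. Therefore $\cS(\cN_j)=F_{\lceil c\rceil}\cN_j$, and
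\[
\cE=\cS(\cN_j)^w,\qquad w=r-c\le\tau.
\]

If $\cN_j$ is supported on the zero section, then $\cE=\cS(\IC(\mathbb W))$ for a variation $\mathbb W$ on an open subset of $W$. In this case we put $\Lambda=0$.

Otherwise we put $\Lambda=\Theta+H$, and construct $\mathbb W$ locally as follows. Let $\cN_j=\IC(\mathbb V)$ and $P\subset\PP(N)$ be as in the previous proof, and $g:P\to W$ the projection. We choose a hermitian metric on $N$ and integrate along the $\Gm$-orbits. We see that a non-zero homogeneous form of degree $w$ is locally $L^2$ on the cone if and only if $w>0$ and its contraction with the Euler vector field is locally $L^2$ on $P$, as a form twisted by $w\xi$. In particular $w>0$, and $w\xi+\Lambda$ is ample by Lemma 3.

Let $h$ be a general section of $k(w\xi+\Lambda)$, for large and divisible $k$. On a fixed log resolution of $P$ and the boundary of the variation, the divisor of $h$ is smooth and transversal to the boundary. So the factor $|h|^{-2/k}$ does not change the $L^2$ condition. Let $U\subset W$ be an open subset on which $k\Lambda$ is trivialized. Over $U$, the section $h$ is a homogeneous function of degree $kw$ on the cone. The twist of $\mathbb V$ by the unitary local system which makes division by $h^{1/k}$ single valued has trivial monodromy along the orbits. Hence it descends to a variation $\mathbb V_0$ on an open subset of $g^{-1}(U)$. Contraction with the Euler vector field and division by $h^{1/k}$ give
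\[
\cE|_U\simeq g_*\cS(\IC(\mathbb V_0))=\cS(\IC(\mathbb W))
\]
by (H1) and (H2). If we change the trivialization of $k\Lambda$ by a unit, then the Hodge norm changes by the $k$-th root of the absolute value of this unit.

In both cases we have obtained a metric on the $\Q$-line bundle $(K_Y+\Lambda)|_{W^\circ}-K_{W^\circ}$, where $W^\circ\subset W$ is a smooth dense open subset on which $\cI$ is trivial. Locally over $W$, it is the Hodge metric on the smallest Hodge bundle of $\mathbb W$, which has rank one. The sheaf $\cE$ consists of the sections of $\omega_Y|_{W^\circ}$ which are locally $L^2$ on $W$ for this metric.

Let $\nu:W'\to W$ be a projective resolution such that $W'\setminus W^\circ$ is a simple normal crossing divisor $\sum Q_\ell$. The description of the extension in (H3) is local. So our metrized bundle extends to a $\Q$-line bundle
\[
M_0=\nu^*(K_Y+\Lambda)-K_{W'}-\Delta,\qquad \Delta=\sum\delta_\ell Q_\ell,
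\]
with the properties listed there, and $M_0$ is nef. By the estimate of the norm in (H3), a section of $\omega_Y|_{W^\circ}$ is locally $L^2$ if and only if its order along each $Q_\ell$ is greater than $\delta_\ell-1$. This means that $\cI=\nu_*\cO_{W'}(-\lfloor\Delta\rfloor)$. We put $M=M_0+\nu^*(\Theta+H-\Lambda)$.
\end{proof}

\begin{example}
Let $S$ be a smooth divisor of dimension $n\ge1$ on a smooth projective variety $X'$ such that $-S|_S$ is ample, and let $Y=kS$ with $k\ge2$. Then $\tau=1-\frac1k$ and $\Ob=\cO_S(kS)$, so we can take $\Theta=-(k-1)S|_S$. For $D=(K_{X'}+S)|_Y$ we have $D-K_Y-\Theta=0$ on $Z$, and $H^n(Y,D)$ surjects onto $H^n(S,K_S)\ne0$. If $\tau$ is replaced by a smaller number, then $\Theta$ can be chosen so that $D-K_Y-\Theta$ is ample, and Theorem 1 (1) becomes false.

On the other hand, let $Y$ be a derived Quot scheme of quotients $\cO_C^e\to Q$ on a smooth projective curve $C$ of any genus ([CK]). If $R$ denotes the kernel, then the fiber of $\Ob$ is $\operatorname{Ext}^1(R,Q)$, which is a quotient of the fixed vector space $\operatorname{Ext}^1(\cO_C^e,\cO_C^e)$. So $\Ob$ is globally generated. Theorem 1 applies with $\Theta=0$ for every rank and degree of $Q$, also when the Quot scheme is reducible or has excess dimension.
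\end{example}

\begin{proof}[Proof of Theorem 1]
We put $L=D-K_Y$.

(1) By Theorem 4 and induction on $j$, we have
\begin{equation}\label{van}
H^i(K^c(G_j)\otimes L)=0\qquad(i>0,\ c\le r)\tag{$\dagger$}
\end{equation}
for all $j$, in particular for $G_l=G$. By Lemma 2 and descending induction on $c$, it follows that $H^i(Y,\Phi^c\otimes D)=0$ for $i>0$ and all $c\ge0$. The case $c=0$ is (1).

(2) Let $c$, $j$, $W$ and $\cI$ be as in Theorem 5. We have homomorphisms
\begin{multline*}
H^0(W,\cI\otimes D)\twoheadleftarrow H^0(K^c(G_j)\otimes L)\to H^0(K^c(G)\otimes L)\\
\twoheadleftarrow H^0(Y,\Phi^c\otimes D)\to H^0(Y,D).
\end{multline*}
The first one is surjective by \eqref{van} for $G_{j-1}$, and the third one because $H^1(Y,\Phi^{c+\epsilon}\otimes D)=0$. Starting from $s\in H^0(W,\cI\otimes D)$, we thus obtain an element of $H^0(Y,D)$. Its restriction to $W$ equals $s$ near $y$ by Lemma 2 (3) and Theorem 5 (1). Since $W$ is integral, it equals $s$ everywhere. This proves (a).

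We apply Theorem 5 (2) to $\frac12H$. The resolution can be chosen to be a composition of blow-ups of $\widetilde W$ with centers outside $W^\circ$. Then there is an effective divisor $E$, supported on $\sum Q_\ell$, such that $M+\frac12\nu^*H-\epsilon E$ is ample for $0<\epsilon\ll1$. Let $M'$ be a general effective $\Q$-divisor with small coefficients in this $\Q$-linear equivalence class, and let $\Delta'=\Delta+\epsilon E+M'$. Then $\Delta'$ has simple normal crossing support, and
\[
\lfloor\Delta'\rfloor=\lfloor\Delta\rfloor,\qquad K_{W'}+\Delta'\sim_\Q\nu^*(K_Y+\Theta+H).
\]
Let $D_W$ be the direct image of $\Delta'$ on $\widetilde W$. Then $K_{W'}+\Delta'$ is the pull-back of $K_{\widetilde W}+D_W$. Since $\nu_*\cO_{W'}(-\lfloor\Delta'\rfloor)=\cI$ is contained in $\cO_W$, no component of $D_W$ has a negative coefficient. The same equality says that $\cJ(\widetilde W,D_W)=\cI$. This proves (b).

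(3) We may assume that $\dim W>0$, for otherwise (a) suffices. The numbers $A^{\dim V}\cdot V$ have bounded denominators, so the inequalities still hold for $(1-2\epsilon)A$ if $\epsilon>0$ is small and rational. We take $D_W$ for $H=\epsilon A$. The construction of Angehrn and Siu in the form of [Ko, Theorem 6.4], which uses the KLT condition only near the given point, yields an effective $\Q$-Cartier divisor $\Gamma\equiv(1-2\epsilon)A|_{\widetilde W}$ such that $y$ is an isolated point of the non-KLT locus of $(\widetilde W,D_W+\Gamma)$. Since
\[
D|_{\widetilde W}-(K_{\widetilde W}+D_W+\Gamma)\equiv\epsilon A|_{\widetilde W},
\]
the Nadel vanishing theorem gives $H^1(\cJ(\widetilde W,D_W+\Gamma)\otimes D)=0$. The point $y$ is isolated in the support of $\cI/\cJ(\widetilde W,D_W+\Gamma)$. Hence $\cI\otimes D$ has a section which does not vanish at $y$. It extends to $Y$ by (a).

(4) We take $\Theta=0$. First we show that, for all $m\gg0$, some element of $H^0(Y,mB)$ does not vanish identically on $Z$. Let $c=r-\tau$, so that $G^c=\omega_X\otimes\cO_X/V^{c+\epsilon}$ on the whole of $X$. Let $j$ be the smallest index with $G_j^c=G^c$, and $y$ a point in the support of $G_j'^{\,c}$. Then $c$ and $j$ are the numbers attached to $y$ in Theorem 5, and $\cI=\cO_W$. By (b), with $H$ small, $(W,D_W)$ is a projective KLT pair and $aB|_W-(K_W+D_W)$ is ample. By the usual base point free theorem ([KMM, 3-1-1]), $H^0(W,mB)\ne0$ for $m\gg0$. These sections extend to $Y$ by (a).

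Now let $m_0>0$, and let $s_1,\dots,s_k$ be a basis of $H^0(Y,m_0B)$. Let $Y'\subset Y$ be their derived zero locus, and suppose that it is not empty. It is again projective and quasi-smooth, and its support is the base locus $\operatorname{Bs}|m_0B|$. We have $K_{Y'}=(K_Y+km_0B)|_{Y'}$, and on this support there is an exact sequence
\[
\cO(m_0B)^{\oplus k}\to\Ob_{Y'}\to\Ob_Y\to0.
\]
So $\Ob_{Y'}$ is nef, and $(a+km_0)B-K_{Y'}$ is ample. By the first step, for $m\gg0$ there is an element of $H^0(Y',mB)$ which does not vanish at some point of $\operatorname{Bs}|m_0B|$. It lifts to $Y$ by the Koszul complex of the $s_i$, because $H^i(Y,(m-im_0)B)=0$ for $1\le i\le k$ by (1). Hence $\operatorname{Bs}|mB|\subsetneq\operatorname{Bs}|m_0B|$ for all large multiples $m$ of $m_0$.

By Noetherian induction, $|2^eB|$ and $|3^eB|$ are free for some $e$. Every large integer is a sum of multiples of $2^e$ and $3^e$, so $|mB|$ is free for all $m\gg0$.
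\end{proof}

\begin{remark}
The semi-ampleness of the moduli part, which was asked in [K1], is now a theorem ([BFMT], [HLS]). What remains is the conjecture of Prokhorov and Shokurov that a bounded multiple is free [PS]. This is a problem of effective freeness on moduli spaces whose singularities are not under control. Theorem 1 solves problems of this kind for projective quasi-smooth moduli spaces, in terms of their tangent and obstruction sheaves. It does not prove the conjecture, since the compactified moduli spaces of Calabi--Yau varieties are not known to carry such a structure with uniform bounds. We also have not obtained Fujita's bound in Theorem 1 (3). By (2), it would follow from the corresponding statement for the multiplier ideal of a pair which is KLT at the given point.
\end{remark}

\begin{thebibliography}{BBLSZ}

\bibitem[A]{A} F. Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math. 240 (2003).

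\bibitem[AS]{AS} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. 122 (1995).

\bibitem[AJ]{AJ} D. Arapura and D. Jaffe, \emph{On Kodaira vanishing for singular varieties}, Proc. Amer. Math. Soc. 105 (1989).

\bibitem[BFMT]{BFMT} B. Bakker, S. Filipazzi, M. Mauri and J. Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov}, preprint, 2025.

\bibitem[BBLSZ]{BBLSZ} B. Bhatt, M. Blickle, G. Lyubeznik, A. Singh and W. Zhang, \emph{Stabilization of the cohomology of thickenings}, arXiv:1605.09492.

\bibitem[BMS]{BMS} N. Budur, M. Musta\c t\u a and M. Saito, \emph{Bernstein--Sato polynomials of arbitrary varieties}, Compos. Math. 142 (2006).

\bibitem[CD]{CD} Q. Chen and B. Dirks, \emph{On $V$-filtration, Hodge filtration and Fourier transform}, Selecta Math. 29 (2023).

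\bibitem[CK]{CK} I. Ciocan-Fontanine and M. Kapranov, \emph{Derived Quot schemes}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

\bibitem[De]{De} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, Progr. Math. 67 (1987).

\bibitem[D]{D} B. Dirks, \emph{Some applications of microlocalization for local complete intersection subvarieties}, preprint, 2023.

\bibitem[F]{F} O. Fujino, \emph{Fundamental theorems for semi log canonical pairs}, Algebr. Geom. 1 (2014).

\bibitem[FF]{FF} O. Fujino and T. Fujisawa, \emph{On semipositivity theorems}, Math. Res. Lett. 26 (2019).

\bibitem[H]{H} J. Han, \emph{A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.

\bibitem[He]{He} J. Hekking, \emph{Graded algebras, projective spectra and blow-ups in derived algebraic geometry}, preprint, 2021.

\bibitem[HLS]{HLS} Z. Hu, K. Liu and Y. Shen, \emph{Semiampleness of Hodge line bundles and b-semiampleness of the moduli part}, arXiv:2611.12744.

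\bibitem[K1]{K1} Y. Kawamata, \emph{Subadjunction of log canonical divisors for a subvariety of codimension 2}, Contemp. Math. 207 (1997).

\bibitem[K2]{K2} Y. Kawamata, \emph{Subadjunction of log canonical divisors II}, Amer. J. Math. 120 (1998).

\bibitem[KMM]{KMM} Y. Kawamata, K. Matsuda and K. Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. 10 (1987).

\bibitem[KR]{KR} A. Khan and D. Rydh, \emph{Virtual Cartier divisors and blow-ups}, preprint, 2018.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of pairs}, Proc. Sympos. Pure Math. 62, Part 1 (1997).

\bibitem[L]{L} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem[O]{O} OpenAI, \emph{Fujita's freeness conjecture}, preprint, github.com/openai/math, 2026.

\bibitem[PS]{PS} Yu. Prokhorov and V. Shokurov, \emph{Towards the second main theorem on complements}, J. Algebraic Geom. 18 (2009).

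\bibitem[S1]{S1} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988); \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).

\bibitem[S2]{S2} M. Saito, \emph{On Koll\'ar's conjecture}, Proc. Sympos. Pure Math. 52, Part 2 (1991).

\bibitem[Sa]{Sa} T. Saito, \emph{The Hodge filtration of a monodromic mixed Hodge module and the irregular Hodge filtration}, preprint, 2022.

\bibitem[SY]{SY} C. Schnell and R. Yang, \emph{Hodge modules and singular Hermitian metrics}, Math. Z. 303 (2023).

\end{thebibliography}

\end{document}
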